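\documentclass[11pt,reqno]{article}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks,allcolors=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\Ny}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\Y}{\mathcal Y}
\newcommand{\FF}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\BB}{\mathscr B}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\tW}{\widetilde W}
\newcommand{\tM}{\widetilde M}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Aff}{\mathrm{Aff}}
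\newcommand{\Lin}{\mathrm{Lin}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator*{\colim}{colim}

\title{\large\textbf{RECONSTRUCTION OF FINITE $F$-GAUGES\\ FROM SMOOTH PROJECTIVE SCHEMES}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a finite extension of $\mathbb Q_p$. We prove that every coherent sheaf on the syntomification of $\OO_K$ with zero \'etale realization is, up to a twist, a direct summand of the cohomology of a smooth projective $\OO_K$-scheme. The proof reconstructs the syntomification, to any finite order, from a Lubin--Tate group of large height.
\end{abstract}

\section{INTRODUCTION}

Let $K$ be a finite extension of $\mathbb Q_p$. Drinfeld \cite{Dri} and Bhatt--Lurie \cite{Bha} attach to $\OO_K$ a formal stack $\OO_K^\Syn$, called $\Sigma''$ when $K=\mathbb Q_p$. Its quasi-coherent complexes are the \emph{$F$-gauges}. A smooth projective $\OO_K$-scheme $X$ has an $F$-gauge $H(X)$, which specializes to the Hodge, de Rham, crystalline, prismatic and \'etale cohomology of $X$.

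Illusie asked whether the stacky approach to de Rham cohomology sees more than the cohomology does. Mondal \cite{Mon} showed that it does not, by recovering the ring stack $\Ga^\dR$ from de Rham cohomology as a right adjoint. He explicitly left aside the stacks $\Sigma,\Sigma',\Sigma''$. Lahoti and Manam \cite{LM} have since shown that a point of $\OO_K^\Syn$ is determined by its ring stack. Both results rest on the affine line, and they leave the geometric question open: \emph{how much of the stack is seen by smooth projective schemes?} After inverting $p$ the answer is very little, because Frobenius eigenvalues must be Weil numbers.

We show that on the infinitesimal neighbourhoods of the reduced locus, whose union is the formal stack $\OO_K^\Syn$, everything is seen. Call a coherent sheaf on such a neighbourhood a \emph{finite $F$-gauge}. These are exactly the coherent $F$-gauges with zero \'etale realization. Our main result, Theorem \ref{main}, is that
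\begin{quote}
\emph{every finite $F$-gauge over $\OO_K$ is, up to a twist, a direct summand of a cohomology sheaf of $H(X)$ for some smooth projective $\OO_K$-scheme $X$.}
\end{quote}
There is no condition on $p$, on the ramification of $K$, or on the weights. So a property that passes to twists and summands, and holds for the cohomology of all smooth projective schemes, holds for all finite $F$-gauges.

The earlier results that we know construct individual examples. Bhatt--Morrow--Scholze \cite[\S2]{BMS} found crystalline torsion invisible in \'etale cohomology, and Li--Liu \cite{LL} studied $u$-torsion in Breuil--Kisin cohomology and gave examples. Petrov \cite{Pet} found liftable varieties with non-degenerate Hodge--de Rham spectral sequence and non-semisimple Sen operator. In characteristic $p$, without liftability, see \cite{ABM,Che} for further examples, and \cite{CF} for generation of the category of $F$-gauges by smooth projective varieties. Generation allows cones, so it does not say which objects occur.

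The proof has three ingredients.
\begin{enumerate}[noitemsep]
\item An adjunction, in the spirit of \cite{Mon} and of the motivic Hopf algebras of Nori and Ayoub. It produces $F$-gauges from diagrams of powers of a $p$-divisible group. The use of linear symmetries of such powers is suggested by Petrov's example.
\item A substitute for the ring $\Ga$. A Lubin--Tate module over a field with residue field $\mathbb F_q$ is linear modulo degree $q$. We deduce that its Tate module determines a point of the stack to an order which grows with $q$.
\item The replacement of a finite diagram of smooth projective schemes by a single one. This combines the Godeaux--Serre method, as in \cite{ABM}, with the description of logarithmic cohomology by root stacks (see \cite{BLMP}).
\end{enumerate}

\subsection{Warning}
We prove nothing about torsion $F$-gauges with nonzero \'etale realization, beyond realizing their finite quotients; see Remark \ref{limit}. We give no bounds for the degree, the twist or the dimension of $X$.

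\subsection{Notations and prerequisites}\label{not}
We use cohomological conventions. We write $\pi$, $k$, $e$ for a uniformizer, the residue field and the absolute ramification index of $K$, and $W$ for the Witt ring scheme, with its operators $F$ and $V$. The following facts are standard.

\begin{enumerate}[label=(\arabic*)]
\item The stack $\OO_K^\Syn$ is obtained from $\OO_K^\Ny$ by gluing two disjoint open immersions $j_\HT,j_\dR\colon\OO_K^\Delta\to\OO_K^\Ny$. A point $x\in\OO_K^\Ny(B)$ is a filtered Cartier--Witt divisor $M\to W$ over $B$ together with an $\OO_K$-algebra structure on the ring stack $W/M$ \cite[\S\S5.3, 6.1]{Bha}. We put $X^x=X(W/M)$, so that $x^*H(X)=R\Gamma(X^x,\OO)$. The functor $H$ satisfies quasi-syntomic descent, which extends it to stacks, and the K\"unneth and blow-up formulas. For $X$ smooth and proper, $H(X)$ is perfect and satisfies Poincar\'e duality \cite{Tan}. Its cohomology sheaves are denoted $H^i(X)$.

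\item The stack $\OO_K^\Syn$ has a flat cover by a regular noetherian affine formal scheme, affine diagonal, and finite cohomological dimension (\cite[Remark 5.5.19]{Bha}, \cite[\S\S2, 4]{Pen}). An ideal of definition is $(p,v_1)$, where $v_1$ is the canonical section of $\OO\{p-1\}/p$. We say that a point or a sheaf has \emph{level $\ell$} if it lives on the closed substack $p^\ell=v_1^{p^\ell}=0$. A \emph{finite $F$-gauge} is a coherent sheaf of some level. This is equivalent to vanishing of the \'etale realization \cite[\S3.1]{Pen}.

It follows that local cohomology identifies $D_{\rm qc}(\OO_K^\Syn)$ with the derived category of ind-finite $F$-gauges, which form a locally noetherian category of finite global dimension. Bounded complexes of finite $F$-gauges will be called \emph{finite complexes}. They are perfect, compact, and stable under duality.

\item The stack $\OO_K^\Syn$ has two points. The closed one is the \emph{Hodge point}, which is also the only closed point of $\OO_K^\Ny$. Both lie in the image of a map $\mathbb A^1_k/\Gm\to\OO_K^\Syn$. Pullback along this map turns an $F$-gauge into an exhaustively filtered complex whose associated graded is the Hodge fibre. For $H(X)$ one gets the conjugate filtration, with graded pieces $R\Gamma(X_k,\wedge^aL_{X_k})[-a]$.

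Suppose that the filtration of $Q$ vanishes in very negative indices. This holds for perfect complexes, for colimits of objects $H(X)$, and for finite limits of these. If the Hodge fibre of $Q$ vanishes, then $Q=0$. If it lies in degrees $\geq r$, then so do all fibres of $Q$ at fields. By (2), we then have $\Hom(Q,P)=0$ for a finite complex $P$ as soon as $r$ is large in terms of $P$. A map whose fibre is such a $Q$ will be called an \emph{$r$-approximation}.

\item Let $M\to W$ be a filtered Cartier--Witt divisor over $B$. Flat locally, $M$ is the pushout of $\Ga^\sharp\subset W$ along a scalar $u\colon\Ga^\sharp\to\Ga^\sharp$. One has $\Hom_W(\Ga^\sharp,\Ga)=\Ga$ and $\Hom_W(\Ga^\sharp,F^j_*\Ga)=0$ for $j\geq1$; see \cite[\S5.2]{Bha}. The $W$-module $M$ is reflexive \cite[\S1.2]{LM}. The map $W^\flat\to(W/M)^\flat$ is an isomorphism, where $R^\flat=\lim_\varphi R/p$ \cite[\S1.1]{LM}. At the Hodge point, $M\to W$ is $(0,V)\colon\Ga^\sharp\oplus F_*W\to W$. For a Cartier--Witt divisor $I\to W$, the map $j_\HT$ gives $M=I$, and $j_\dR$ gives the pullback of $F_*I$ along $F\colon W\to F_*W$.
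\end{enumerate}

\section{Recovering $F$-gauges from smooth projective schemes}

Call an $F$-gauge $E$ \emph{approximable} if, for all finite complexes $P,P'$, every composite $P\to E\to P'$ factors through $H(X)\{n\}[i]$ for some smooth projective $X$ and some $n,i$.

\begin{lemma}\label{closure}
Approximable objects are stable under shifts, twists, retracts, filtered colimits, and pushforward from a finite unramified extension of $K$. If $E,E'$ are approximable and $E'$ is perfect, then $E'^\vee$ and $E\otimes E'$ are approximable. An object which has, for every $r$, an $r$-approximation to an approximable object is approximable.
\end{lemma}

\begin{proof}
For filtered colimits, use compactness of $P$. For pushforward, use that it is both left and right adjoint to pullback. For duals, use Poincar\'e duality. For the last assertion, the map to $P'$ extends along an $r$-approximation when $r$ is large, by \S\ref{not}(3).

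Given $P\to E\otimes E'\to P'$, factor the composite $P\otimes E'^\vee\to E\to P'\otimes E'^\vee$ through $H=H(X)\{n\}[i]$. Tensoring with $E'$ and composing with coevaluation and evaluation shows that the original composite factors through $H\otimes E'$. Now repeat the argument for the other factor and use the K\"unneth formula.
\end{proof}

The next lemma is proved in \S\ref{approx}.

\begin{lemma}\label{diagram}
Let $(\mathfrak X_i)$ be a diagram of stacks over $\OO_K$ indexed by a finite poset. Suppose that each $\mathfrak X_i$ receives a smooth, projective, surjective map from a smooth projective $\OO_K$-scheme. Then $\lim_iH(\mathfrak X_i)$ is approximable.
\end{lemma}

Our diagrams come from Lubin--Tate theory. Let $L/K$ be unramified, with residue field $\mathbb F_q$, where $q=p^f$ and $f\geq3$. Put $\ZZ_q=W(\mathbb F_q)$, with Frobenius $\sigma$, and $\Y=\OO_L^\Syn$. Let $\Y_\ell\subset\Y$ be the locus of level $\ell$. By \S\ref{not}(4), a point $x\in\OO_L^\Ny(B)$ determines a lift $\iota_x\colon\ZZ_q\to W(B)$ of $\ZZ_q\to(W/M)(B)$.

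Let $G$ be the Lubin--Tate $\OO_L$-module with $[\pi](X)=\pi X+X^q$. Let $T$ and $S$ be the fibres of $\lim_{[\pi]}G\to G$ over $0$ and over the point $\pi$. So $T$ is the Tate module and $S$ is a $T$-torsor. Put $\E=H(BT)$. A subscript $x$ denotes the fibre at $x\in\Y(B)$.

\begin{lemma}\label{LT}
\begin{enumerate}[label=\textup{(\arabic*)},noitemsep]
\item $T^x$ and $S^x$ are affine and faithfully flat over $B$. Quasi-coherent sheaves on $S^\Ny\times_\Y\Y_\ell$ have no higher cohomology.
\item $\E$ is perfect. Its cohomology is the exterior algebra on a vector bundle $\M$ of rank $ef$, with $\M_x=\Hom(T^x,\Ga)$. If $\lambda=\det\M$, the projection $\E\to\lambda[-ef]$ has a section.
\item The map $B\otimes_{\E_x}B\to\OO(T^x)$ is an isomorphism. The same holds for $\OO(S^x)$ if the second augmentation is the one given by the point $S$ of $BT$.
\item Modulo $p$, the determinant of the $p$-th power map on $\M$ is locally a unit times $v_1$.
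\end{enumerate}
\end{lemma}

\begin{proof}
(1) Affineness follows from formula \eqref{Tx} below and its analogue for $S$. The Hodge cohomology of $T$ and of $S$ is nonzero and lies in degree $0$, which gives faithful flatness by \S\ref{not}(3). Since $S$ is perfectoid, $S^\Ny$ is the quotient of an affine formal scheme by $\Gm$ \cite[\S5.5]{Bha}.

(2) We may pass to the completed maximal unramified extension. There $G$ is a direct factor of $A[p^\infty]$ for a formal abelian scheme $A$, by Honda--Tate and Serre--Tate theory. We have $H(BT_pA)=H(A)$, because $\lim_pA$ has trivial cohomology. So the first claim follows from the same statement for $A$. The multiplication $\E\otimes\E\to\lambda[-ef]$ is then a perfect pairing, and the dual of the augmentation is a section.

(3) By \S\ref{not}(3) we may work at the Hodge point. There $S^x=T^x=T_{\mathbb F_q}\times\Ga^\sharp$, which is Cartier dual to the formal Lie group $G^\vee\times\widehat{\mathbb G}_a$. The claim is Koszul duality for a power series ring, as in \cite[\S3]{Mon}.

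(4) On $\OO_L^\Delta\otimes\mathbb F_p$ the $p$-th power map is the prismatic Frobenius. Since $\dim G=1$, its determinant cuts out the Hodge--Tate divisor, as does $v_1$. The complement of this open substack of $\Y\otimes\mathbb F_p$ is the Hodge point, which has codimension two.
\end{proof}

The following reconstruction statement is proved in \S\ref{recon}.

\begin{lemma}\label{key}
Let $\FF$ be a finite $F$-gauge of level $\ell$ over $\OO_K$, and denote its pullback to $\Y$ also by $\FF$. If $f$ is large enough, the following hold for all $x,y\in\Y(B)$ and all $\OO_L$-linear isomorphisms $\theta\colon T^y\to T^x$.
\begin{enumerate}[label=\textup{(\arabic*)},noitemsep]
\item If $y$ is lifted to $\OO_L^\Ny(B)$, then $x$ has a unique lift with $\iota_x=\iota_y$. Moreover, $x$ has level $\ell$ if and only if $y$ does.
\item If $x$ and $y$ have level $\ell$, there is a map $\beta(\theta)\colon H^0(\FF_y)\to H^0(\FF_x)$. These maps are compatible with base change and with isomorphisms of $x$ and of $y$, and $\beta(\mathrm{id})=\mathrm{id}$.
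\end{enumerate}
\end{lemma}

\begin{theorem}\label{main}
Let $\FF$ be a finite $F$-gauge over $\OO_K$. There are a smooth projective $\OO_K$-scheme $X$, integers $n,i$, and a finite complex $P$ in degrees $\leq0$ with $H^0(P)=\FF$, such that the projection $P\to\FF$ factors as
\[P\longrightarrow H(X)\{n\}[i]\longrightarrow\FF.\]
In particular, $\FF$ is a direct summand of $H^i(X)\{n\}$. Likewise, for every map $x\colon\Spf B\to\OO_K^\Syn$, the module $H^0(x^*\FF)$ is a direct summand of $H^i(x^*H(X)\{n\})$, naturally in $x$.
\end{theorem}

\begin{proof}
Let $\FF$ have level $\ell$. Choose $L$ as in Lemma \ref{key}, with $[L:K]$ prime to $p$. Then $\FF$ is a direct summand of the pushforward of its pullback to $\Y$, and a smooth projective $\OO_L$-scheme is smooth and projective over $\OO_K$. So it suffices to prove the theorem for $\FF$ on $\Y$.

Let $\Lin$ be the category of finite free $\OO_L$-modules, and $\Aff$ the category with the same objects and affine-linear maps. Pulling back $\lim_{[\pi]}G\to G$ along $a\mapsto[a](\pi)$ gives an extension $\widetilde T$ of the constant sheaf $\OO_L$ by $T$. The formula
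\[B(T\otimes U)=[U/\widetilde T\otimes U]\]
makes $B(T\otimes U)$ a product-preserving functor of $U\in\Aff$. The space of paths between the points $0,1\in\OO_L$ of $BT$ is $S$. Put $\E(U)=H(B(T\otimes U))$. The functor $U\mapsto\E(U)^\vee$ extends to a colimit-preserving symmetric monoidal functor on presheaves of spectra,
\[\Phi\colon\mathrm{Fun}(\Aff^{\rm op},\mathrm{Sp})\to D_{\rm qc}(\Y).\]
Its right adjoint $\Psi$ is given by $\Psi(E)(U)=R\Gamma(\Y,E\otimes\E(U))$.

Every object $\Phi(N)$ is approximable. Indeed, $N=\colim_j\Sigma^{\infty-j}\Omega^{\infty-j}N$, and the suspension spectrum of a pointed presheaf is a retract of the unpointed one. Every presheaf of spaces is a colimit of representables indexed by a poset \cite[\S4.2.3]{Lur}, hence a filtered colimit of such colimits over finite posets. By Lemma \ref{closure}, it therefore suffices to treat the perfect complex $\lim_i\E(U_i)$ for a diagram indexed by a finite poset. This complex is the filtered colimit over $n$ of $\lim_iH(B(G[\pi^n]\otimes U_i))$. By Raynaud's theorem \cite[3.1.1]{BBM}, the classifying stack of a finite flat commutative group scheme is a quotient $[A'/A]$ of projective abelian schemes. So Lemma \ref{diagram} applies.

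We now compute $\Phi\Psi$. For points $x\in\Y(B')$ and $y\in\Y(B)$, put
\[\BB_{x,y}=y^*\Phi(\E_x(-))=\int^{U\in\Aff}\E_x(U)\otimes_{\mathbb S}\E_y(U)^\vee .\]
This is an $E_\infty$-algebra over both $B'$ and $B$. As $x$ varies it defines a quasi-coherent algebra $\BB_y$ on $\Y$. For a finite complex $E$, the functor $R\Gamma(\Y,E\otimes-)$ commutes with colimits, so
\begin{equation}\label{kernel}
y^*\Phi\Psi(E)=R\Gamma(\Y,E\otimes\BB_y).
\end{equation}
The unit of the adjunction for $y^*\Phi$ gives maps of $E_\infty$-algebras, natural in $U\in\Aff$,
\begin{equation}\label{unit}
\E_x(U)\otimes_{B'}\BB_{x,y}\longrightarrow\E_y(U)\otimes_B\BB_{x,y}.
\end{equation}
The counit gives a map $\BB_{y,y}\to B$, along which \eqref{unit} becomes the identity.

\begin{lemma}\label{conn}
$\BB_{x,y}$ is connective.
\end{lemma}

\begin{proof}
Filter both factors by their Postnikov towers. Translations act trivially on the cohomology of $\E(U)$. So it suffices to treat the coend over $\Aff$ of $N[-d]$ and $Q[c]$, where $N(U)=\wedge^d(\M_x\otimes_{\OO_L}U^\vee)$ and $Q$ is a polynomial functor of degree $\leq c$ from $\Lin$ to abelian groups.

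We have $\Lin(-,U)=\Aff(-,U)/U$, with $U$ acting freely. Hence the coend of $N$ and $Q$ over $\Aff$ is the coend over $\Lin$ of $N$ and $U\mapsto Q(U)\otimes\Sigma^\infty_+BU$. The $j$-th homotopy group of the latter is $Q(U)\otimes\wedge_\ZZ^jU$, of degree $\leq c+j$. So we may replace $\Aff$ by $\Lin$.

The cobar complex of the divided power coalgebra is a resolution of $\wedge^d$. Its term in homological degree $d-s$ is a sum of functors $\Gamma^{a_1}\otimes\dots\otimes\Gamma^{a_s}$ with all $a_i\geq1$. If $s>c$, such a term has zero coend with $Q$. This is Pirashvili's vanishing lemma, whose proof we recall. By adjunction, the coend can be computed over $\Lin^s$, against $Q(U_1\oplus\dots\oplus U_s)$. That functor is a sum of functors each constant in some variable, and the other factor vanishes when that variable is $0$. The remaining terms have $s\leq c$, so they contribute in homological degrees $\geq(d-s)-d+c\geq0$.
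\end{proof}

By Lemma \ref{LT}(2), the map \eqref{unit} for $U=\OO_L$ has a component $\delta\colon\lambda_x\otimes\BB_{x,y}\to\lambda_y\otimes\BB_{x,y}$. Define an $F$-gauge $C$ by
\[y^*C=R\Gamma(\Y,\FF\otimes\BB_y[1/\delta]).\]
By \eqref{kernel}, $C=\colim_n\Phi\Psi(\FF\otimes\lambda^{-n})\otimes\lambda^n$. The line bundle $\lambda$ is a retract of a shift of $\E$, so it is approximable. Hence $C$ is approximable. Restricting to $x=y$ and applying the counit gives a map $C\to\FF$.

\begin{lemma}\label{split}
$C$ lies in degrees $\leq0$, its cohomology sheaves have level $\ell$, and $H^0(C)\to\FF$ has a section.
\end{lemma}

\begin{proof}
Let $y\in\OO_L^\Ny(B)$. Let $J_y\to\Y_\ell\times\Spec B$ be the relative spectrum of $\pi_0(\BB_y[1/\delta]|_{\Y_\ell})$. Over $J_y$ the maps \eqref{unit} are isomorphisms, because $\delta$ is the determinant of the map on $H^1$. By Lemma \ref{LT}(3) they induce an $\OO_L$-linear isomorphism $\theta\colon T^y\to T^x$ and a map $S^y\to S^x$, where $x\colon J_y\to\Y_\ell$ is the projection.

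By Lemma \ref{key}(1), $x$ lifts to an affine map $J_y\to\OO_L^\Ny$. After the faithfully flat base change $B\to\OO(S^y)$, the map $S^y\to S^x$ lifts it further to an affine map to $S^\Ny$. By Lemma \ref{LT}(1), quasi-coherent sheaves on $J_y$ therefore have no higher cohomology. Together with Lemma \ref{conn}, this shows that $y^*C$ is connective and that
\[H^0(y^*C)=\Gamma(J_y,H^0(x^*\FF)).\]
Moreover, $y^*C$ is a module over the connective ring $R\Gamma(\Y_\ell,\BB_y[1/\delta])$. By Lemma \ref{key}(1), the equations of $\Y_\ell$, pulled back along $y$, vanish in its $\pi_0$. Apply this to the infinitesimal quotients of the noetherian cover of $\Y$, pass to the limit, and use Nakayama's lemma. This proves the first two assertions.

Finally, $\beta(\theta)$ defines a map $H^0(y^*\FF)\to\Gamma(J_y,H^0(x^*\FF))$ that is compatible with base change and with isomorphisms of $y$ in $\Y$. So it descends to a map $\FF\to H^0(C)$. The map $H^0(C)\to\FF$ is restriction to a section of $J_y$ on which $x=y$ and $\theta=\mathrm{id}$. Hence the composite is $\beta(\mathrm{id})=\mathrm{id}$.
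\end{proof}

Let $C'$ be the fibre of $C\to\FF$. By Lemma \ref{split}, $C'$ lies in degrees $\leq0$, and the boundary map $\FF\to C'[1]$ lifts to $(\tau^{\leq-1}C')[1]$. By \S\ref{not}(2), $\tau^{\leq-1}C'$ is a filtered colimit of finite complexes in degrees $\leq-1$. So the boundary map factors through $Q[1]$ for one such complex $Q$. Let $P$ be the fibre of $\FF\to Q[1]$. It is a finite complex in degrees $\leq0$ with $H^0(P)=\FF$, and $P\to\FF$ factors through $C$. Since $C$ is approximable, the theorem follows.
\end{proof}

\begin{corollary}\label{cor}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Every coherent prismatic crystal on $\OO_K$ killed by a power of $(p,I)$ is, up to a twist, a direct summand of the prismatic cohomology of a smooth projective $\OO_K$-scheme. For example, if $(\mathfrak S,E)$ is a Breuil--Kisin prism, then for all $a,b\geq1$ the module $\mathfrak S/(p^a,E^b)$ is a direct summand of some $H^i_\Delta(X/\mathfrak S)$.
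\item Let $N$ be a finite abelian $p$-group with an endomorphism $\Theta$ such that $\Theta^p-\Theta$ is nilpotent. Then $(N,\Theta)$ is a direct summand of a diffracted Hodge cohomology group, with its Sen operator, of a smooth projective $\ZZ_p$-scheme.
\item An automorphism of a point $x\in\OO_K^\Syn(B)$ which acts trivially on the groups $H^i(x^*H(X))$ for all smooth projective $X$ is the identity.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) A coherent sheaf of level $\ell$ on the open substack $\OO_K^\Delta\subset\OO_K^\Syn$ extends to a finite $F$-gauge.

(2) By \cite[Theorem 3.5.8]{BL}, $(N,\Theta)$ is a coherent sheaf on the Hodge--Tate divisor. Extend it as in (1). Twisting by $\OO\{n\}$ adds $n$ to $\Theta$. Replacing $X$ by $X\times\mathbb P^j$ replaces $n$ by $n+j$, so we can arrange that $n$ kills $N$.

(3) Taking $X=\mathbb P^1$ shows that the automorphism acts trivially on $x^*\OO\{1\}$. By the theorem it acts trivially on $H^0(x^*\FF)$ for all finite $\FF$, hence for all ind-finite $\FF$. Take $\FF$ to be the algebra of an affine flat cover of the locus of level $\ell$, where $x$ has level $\ell$. The automorphism group of $x$ acts freely on the fibre of this cover.
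\end{proof}

\section{Lubin--Tate reconstruction}\label{recon}

We first show that a finite $F$-gauge depends only on a truncation of the filtered Cartier--Witt divisor. This step takes place over $K$, so its bounds do not depend on $L$.

For $x\in\OO_K^\Ny(B)$, put $\tW=W\otimes_{\iota_x,W(k)}\OO_K$. Let $\xi\colon\tM_x\to\tW$ be the fibre of $\tW\to W/M$. It is a quasi-ideal with cone $W/M$ \cite[\S1.3]{Dri}, and $M=\xi^{-1}(W)$. Hence, if $\iota_x=\iota_y$, isomorphisms $y\to x$ are the same as isomorphisms of $\tW$-modules $\tM_y\to\tM_x$ that commute with $\xi$. Flat locally, $\tM_x\simeq M\oplus W^{e-1}$ as a $W$-module. Consider the sheaves of $\tW$-modules and the maps
\[D_n(x)=\Hom_W(\tM_x,W_n),\qquad \xi^*\colon\Hom_W(\tW,W_n)\to D_n(x).\]
By \S\ref{not}(4), locally
\begin{equation}\label{Dn}
D_n(x)\simeq\{(w,a)\in W_n\times\Ga: w_0=ua\}\oplus W_n^{e-1}.
\end{equation}
So $D_{j+1}(x)\to D_j(x)$ is surjective, and its kernel $\Hom_W(\tM_x,F_*^j\Ga)$ is a vector bundle of rank $e$.

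Let $\mathcal P$ be the stack of pairs $(x,y)$ of points of $\OO_K^\Ny$ of level $\ell$ with $\iota_x=\iota_y$. Let $\I_n\to\mathcal P$ classify the $\tW$-linear isomorphisms of towers $(D_j(x))_{j\leq n}\to(D_j(y))_{j\leq n}$ that commute with $\xi^*$. Write $\I_n^\HT$ and $\I_n^\dR$ for the parts where both points lie in the image of $j_\HT$, respectively of $j_\dR$.

For a point $x$ of $\OO_K^\Delta$, Frobenius induces a surjection $\mathrm{pr}\colon\tM_{j_\dR x}\to F_*\tM_{j_\HT x}$ with kernel $(\Ga^\sharp)^e$. By \S\ref{not}(4), the map $\psi\mapsto V\circ\psi\circ\mathrm{pr}$ identifies $D_n(j_\HT x)$ with the kernel of $D_{n+1}(j_\dR x)\to D_1(j_\dR x)$, compatibly with $\xi^*$. Restriction to this kernel defines
\[\tau\colon\I_{n+1}^\dR\to\I_n^\HT .\]

\begin{lemma}\label{finite}
Let $\FF$ be a finite $F$-gauge of level $\ell$. For large $n$ there is a map $\beta\colon H^0(\FF_y)\to H^0(\FF_x)$ over $\I_n$ which is the identity on the diagonal. It can be chosen so that its pullbacks along $\I_{n+1}^\dR\to\I_n^\dR$ and along $\tau$ agree under the gluing isomorphism of $\FF$.
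\end{lemma}

\begin{proof}
By \eqref{Dn}, $D_j(x)$ is locally an affine space on which the Teichm\"uller units act with positive weights. Equivariant maps between two such spaces form an affine space. So $\I_n\to\mathcal P$ is affine.

We have $\lim_nD_n(x)=\Hom_W(\tM_x,W)$, and $\tM_x$ is reflexive. Hence $\lim_n\I_n$ classifies isomorphisms $y\to x$, and it carries a tautological map $\beta$. The stack $\mathcal P$ is quasi-compact with affine diagonal, and $\FF$ is finitely presented. So $\beta$ is defined over some $\I_n$.

In the limit, $\I^\dR_n$ and $\I_n^\HT$ both classify isomorphisms in $\OO_K^\Delta$, and $\tau$ is the identity. The two pullbacks of $\beta$ agree there, since the gluing isomorphism is a map of sheaves on $\OO_K^\Delta$. So they agree after increasing $n$.
\end{proof}

We now recover these truncations from $T^x$, for $x\in\OO_L^\Ny(B)$. Note that $\tW=W\otimes_{\iota_x,\ZZ_q}\OO_L$. Let $Z=\lim_{[\pi]}\mathbb A^1_{\OO_L}$, so that $T$ is the fibre over $0$ of the flat map $Z\to\mathbb A^1$. The special fibre of $Z$ is the perfect affine line. Hence $Z(R)=R^\flat$ for $p$-complete animated $\OO_L$-algebras $R$, and $Z(\tW)=Z(W/M)$ by \S\ref{not}(4). Therefore
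\begin{equation}\label{Tx}
T^x=Z(\tW)\times_{\tW}\tM_x .
\end{equation}
Write $\mu\colon T^x\to\tM_x$ for the projection, and $\varepsilon=\xi\mu$. Put $\tW^{(m)}=W\otimes_{\iota_x\sigma^{-m}}\OO_L$. The $\OO_L$-algebra map $F^m\colon\tW^{(m)}\to\tW$ induces a bijection on $Z$. So there is a canonical map $\varepsilon^{(m)}\colon T^x\to\tW^{(m)}$ with $F^m\varepsilon^{(m)}=\varepsilon$.

The maps $\mu$ and $\varepsilon^{(m)}$ are $\OO_L$-linear for the module structures on their targets given by the power series of $G$. Here $\tM_x$ is a non-unital ring with product $a\cdot b=\xi(a)b$.

For $\iota\colon\ZZ_q\to W(B)$, write $\Hom_\iota$ for the sheaf of $\iota$-linear homomorphisms. Then $\M_x=\bigoplus_{j\in\ZZ/f}\M_{x,j}$, where $\M_{x,j}=\Hom_{\iota_x\sigma^j}(T^x,\Ga)$. Modulo $p$, the $p$-th power gives maps $h_j\colon\M_{x,j}^{(p)}\to\M_{x,j+1}$.

\begin{lemma}\label{linear}
Fix $\ell$ and $m\geq2$, and let $f$ be large enough. For all $x\in\OO_L^\Ny(B)$ of level $\ell$ and all $n\leq m$, composition with $\mu$ and with $\varepsilon^{(m)}$ gives $W\otimes\OO_L$-linear isomorphisms
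\[D_n(x)\simeq\Hom_{\iota_x}(T^x,W_n),\qquad\Hom_W(\tW^{(m)},W_n)\simeq\Hom_{\iota_x\sigma^{-m}}(T^x,W_n).\]
At the Hodge point, $h_j$ is an isomorphism exactly when $j\neq-1,0$.
\end{lemma}

\begin{proof}
At a geometric point, $\xi(\tM_x)$ is a proper ideal of the local ring $\tW$. So the image of $\xi(a)$ in $\tW/(V,\pi)$ is nilpotent for the universal section $a$ of $\tM$. This section lives over the quasi-compact locus of level $\ell$ in $\OO_K^\Ny$, so the order of nilpotence is bounded independently of $L$. It follows that $\varepsilon^s$ and $(\varepsilon^{(m)})^s$ vanish modulo $V^m$, for some $s$ independent of $L$.

The group law of $G$ and the series $[a]$ are linear modulo degree $q$. So if $q>2s$, their nonlinear terms are killed by every $W$-linear map to $W_n$. This shows that the two maps in the statement are well defined and linear.

Filter $W_n$ by powers of $V$. The sources are exact for this filtration, by \eqref{Dn}, and the targets are left exact. So it suffices to show that for $0\leq j<m$ the maps of vector bundles
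\[\Hom_W(\tM_x,F^j_*\Ga)\to\M_{x,j},\qquad\Hom_W(\tW^{(m)},F^j_*\Ga)\to\M_{x,j-m}\]
are isomorphisms. This can be checked at the Hodge point. There
\[\tM_x=\Ga^\sharp\oplus VW\oplus\bigoplus_{0<i<e}W\pi^i,\qquad T^x=\Ga^\sharp\times\Spec\mathbb F_q[X^{1/p^\infty}]/(X).\]
Let $z$ be the coordinate on $\Ga^\sharp$.

The element $\varepsilon$ is the image of an element $\sum_i\pi^i[a_i]$ of $W(\mathbb F_q[[X^{1/p^\infty}]])\otimes_{\ZZ_q}\OO_L$, which we also call $\varepsilon$. It satisfies $a_0=X$ and $F^f\varepsilon=\varepsilon(\pi+\varepsilon^{q-1})$. Thus
\[\varepsilon=F^{-nf}(\varepsilon)\prod_{j=1}^n\bigl(\pi+F^{-jf}(\varepsilon)^{q-1}\bigr)\quad\text{for all }n.\]
Newton polygons are additive in products \cite[Chapter 1]{FF}. So the polygon of $\varepsilon$ drops by $(q-1)q^{-j}$ on its $j$-th segment, and $a_i$ has $X$-adic valuation $q^{-i}$.

Write $\varepsilon=\sum_{i<e}w_i\pi^i$ with $w_i\in W$. The zeroth Witt coordinate of $w_i$ is $a_i$, and the first Witt coordinate of $w_0$ is a nonzero constant times $a_e^p$. Up to constants, the obvious bases of the sources therefore map to
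\[
\begin{array}{ll}
z,\ a_1,\dots,a_{e-1}&\text{in }\M_{x,0},\\[2pt]
a_1^{p^j},\dots,a_e^{p^j}&\text{in }\M_{x,j}\text{ for }j\geq1,\\[2pt]
a_0^{p^{j-m}},\dots,a_{e-1}^{p^{j-m}}&\text{in }\M_{x,j-m}.
\end{array}
\]
By taking $p$-th powers, the second row gives elements of $\M_{x,j}$ for every $1\leq j<f$. In each row the functions of $X$ have distinct valuations less than $1$, so each row is linearly independent. Since $\M$ has rank $ef$, every $\M_{x,j}$ has rank $e$, and for $f>m$ all the rows are bases.

These bases show that $h_j$ is an isomorphism for $1\leq j\leq f-2$. The element $z$ is killed by $h_0$ and is not in the image of $h_{-1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
(1) The claim about levels follows from Lemma \ref{LT}(4).

For a point $x_0$ of $\OO_L^\Delta$ we have $\iota_{j_\HT x_0}=\iota_{j_\dR x_0}\sigma$. So the \'etale map $\OO_L^\Ny\to\Y\times\Spf\ZZ_q$ is a monomorphism, hence an open immersion. To a geometric point $(x,\iota)$ of the target, attach the set $J\subset\ZZ/f$ of indices $j$ for which $h_j$, numbered by means of $\iota$, is not an isomorphism. This set depends only on $\iota$ and on the $\OO_L$-module $T^x$. Changing $\iota$ translates it.

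The set $J$ is nonempty by Lemma \ref{LT}(4). By Lemma \ref{linear} it equals $\{-1,0\}$ at the Hodge point, so it is contained in $\{-1,0\}$ on all of $\OO_L^\Ny$. The sets of $j_\dR x_0$ and $j_\HT x_0$ differ by a shift by one, so they are $\{0\}$ and $\{-1\}$. Thus the open substacks $\OO_L^\Ny$, $j_\dR(\OO_L^\Delta)$ and $j_\HT(\OO_L^\Delta)$ are defined by $J\subset\{-1,0\}$, $J=\{0\}$ and $J=\{-1\}$. This proves (1). It also shows that the lift of $x$ lies in the image of $j_\dR$ or $j_\HT$ exactly where $y$ does.

(2) Choose $n$ as in Lemma \ref{finite}. Choose $m>n$ with $p^{m-1}=0$ in $W_{n+1}(\ZZ/p^\ell)$. Then choose $f$ as in Lemma \ref{linear}.

First let $x,y\in\OO_L^\Ny(B)$ have level $\ell$, with $\iota_x=\iota_y$. The $\OO_L$-module $\Hom_{\ZZ_q}(\OO_L,\ZZ_q)$ is free of rank one. So the second isomorphism of Lemma \ref{linear} says that, for $j\leq m$, the $\OO_L$-linear maps $T^x\to\tW^{(m)}/V^j$ form a free $\tW^{(m)}/V^j$-module on $\varepsilon^{(m)}$. Hence
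\[\theta^*\varepsilon_x^{(m)}\equiv a\,\varepsilon_y^{(m)}\pmod{V^m}\]
for a unit $a$, unique modulo $V^m$. Since $F^mV^m=p^m$, the unit $b=F^m(a)$ is well defined modulo $V^{n+1}$, and $\theta^*\varepsilon_x\equiv b\,\varepsilon_y$ modulo $V^{n+1}$. By the first isomorphism of Lemma \ref{linear},
\[\rho(\theta)=b^{-1}\theta^*\colon D_j(x)\to D_j(y),\qquad j\leq n+1,\]
is an isomorphism of towers commuting with $\xi^*$. So it is a point of $\I_{n+1}$. Let $\beta(\theta)$ be the value at $\rho(\theta)$ of the map in Lemma \ref{finite}. It is natural in $x$ and $y$, and $\beta(\mathrm{id})=\mathrm{id}$.

It remains to descend $\beta$ to $\Y$. By the proof of (1), we must show that for $x,y\in\OO_L^\Delta(B)$ with the same $\iota$, the lifts by $j_\dR$ and by $j_\HT$ give the same $\beta(\theta)$. By Lemma \ref{finite} it suffices to check that $\tau\rho_\dR(\theta)=\rho_\HT(\theta)$ in $\I_n^\HT$.

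We have $\varepsilon^{(m)}_\HT=F\varepsilon^{(m)}_\dR$, so $a_\HT\equiv F(a_\dR)$ modulo $V^{m-1}$. As $F^mV^{m-1}=p^{m-1}F$, this gives $b_\HT\equiv F(b_\dR)$ modulo $V^n$. Under Lemma \ref{linear}, the inclusion $D_n(j_\HT x)\to D_{n+1}(j_\dR x)$ is composition with $V\colon W_n\to W_{n+1}$, which commutes with $\theta^*$. The claim now follows from the identity $b\cdot V(\psi)=V(F(b)\psi)$.
\end{proof}

\section{Approximation of diagrams}\label{approx}

In this section all schemes are over $\OO_K$. Let $X$ be smooth and projective of pure relative dimension. Call closed subschemes $Z_1,\dots,Z_s\subset X$ an \emph{arrangement} if they are \'etale locally coordinate subspaces (or empty) in a common system of coordinates. Write $H(X;Z_\bullet)$ for the total fibre of the cube $J\mapsto H(\bigcap_{j\in J}Z_j)$.

\begin{lemma}\label{root}
Let $Z_\bullet$ be an arrangement of divisors, and let $\mathfrak X_n\to X$ be the stack of $p^n$-th roots of all the $Z_j$. Then $H(\mathfrak X_n)$ is approximable.
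\end{lemma}

\begin{proof}
Fix $r$. Let $\mathcal V$ be the sum of $\OO$ and the tautological line bundles, and put $\mathfrak P=\mathbb P(\mathcal V^{\oplus(r+1)})$. Then $H(\mathfrak X_n)$ is a retract of $H(\mathfrak P)$. The stack $\mathfrak P$ is smooth and tame, of relative dimension $c+r$ say, and has a projective coarse space. Its stacky locus has codimension $>r$ in the special fibre.

By Lemma \ref{closure} we may make an unramified extension of degree prime to $p$. By Bertini's theorem, $c$ general hypersurfaces of large degree $d$ then cut out a smooth projective scheme $Y\subset\mathfrak P$. It suffices to show that $H(\mathfrak P)\to H(Y)$ is an $r$-approximation.

In Hodge weights $a>r$ there is nothing to check. Let $a\leq r$. The conormal sequence and the Koszul resolution filter the cone of $R\Gamma(\mathfrak P_k,\wedge^aL)\to R\Gamma(Y_k,\Omega^a)$ by sums of
\[R\Gamma\bigl(\mathfrak P_k,\wedge^{a-i}L\otimes\OO(-(i+j)d)\bigr)[i+j],\qquad 0\leq i\leq a,\quad 0\leq j\leq c,\quad i+j\geq1 .\]
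By tameness, the pushforward of $\wedge^{a-i}L$ to the coarse space is locally a bounded complex of maximal Cohen--Macaulay modules in degrees $\geq0$. By duality and Serre vanishing, for large $d$ the displayed complexes lie in degrees $\geq c+r-i-j\geq r-a$. After the shift $[-a]$ they lie in degrees $\geq r$, as required.
\end{proof}

\begin{lemma}\label{arr}
$H(X;Z_\bullet)$ is approximable for every arrangement.
\end{lemma}

\begin{proof}
Blow up $Z_1$. The exceptional divisor and the strict transforms of $Z_2,\dots,Z_s$ form an arrangement, and strict transform commutes with their intersections. Both facts are clear in coordinates. The blow-up formula, applied to each intersection of $Z_2,\dots,Z_s$, shows that $H(X;Z_\bullet)$ is unchanged. Doing this for each index in turn, we may assume that all $Z_j$ are divisors. Let $\mathfrak Z_{n,j}\subset\mathfrak X_n$ be their roots.

We compute the Hodge cohomology sheaves of $\mathfrak X_n$ on $X_k$. By the K\"unneth formula it suffices to treat $t=0$ in $\mathbb A^1$. Here $\mathfrak X_n=[\Spec k[z,w^{\pm1}]/\Gm]$, with $t=z^{p^n}w$, where $z$ and $w$ have weights $1$ and $-p^n$. The complex $\wedge^*L$ is $\Omega^*[c]$, with differential $dz\mapsto zc$ and $d\log w\mapsto0$. Its part of weight zero has cohomology
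\[k[t,c]/(tc)\otimes\wedge(d\log w),\qquad dt=t\,d\log w .\]
For $\mathfrak Z_n$ we get $k[c]\otimes\wedge(d\log w)$. The transition from $n$ to $n+1$ sends $c$ to $pc=0$.

Two things follow. First, $H(X;Z_\bullet)\to H(\mathfrak X_n;\mathfrak Z_{n,\bullet})$ is an isomorphism by \S\ref{not}(3), since on both sides the Hodge sheaves are $\Omega^*(\log Z)(-Z)$, where $Z=\sum Z_j$. Second, the Hodge sheaves of $\colim_nH(\mathfrak X_n)$ are $\Omega^*(\log Z)$.

Let $d$ be the relative dimension of $X$. Cup product and the trace of $X$ now give compatible pairings $H(\mathfrak X_n)\otimes H(X;Z_\bullet)\to\OO\{-d\}[-2d]$, and so a map
\[\colim_nH(\mathfrak X_n)\longrightarrow H(X;Z_\bullet)^\vee\{-d\}[-2d].\]
On Hodge fibres this is Serre duality for logarithmic forms. So it is an isomorphism. We conclude by Lemmas \ref{root} and \ref{closure}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{diagram}]
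We first reduce to schemes. Over $\mathfrak X_i$, take the fibre product of the pullbacks of the given atlases of all $\mathfrak X_j$ with $j\geq i$. These atlases are functorial in $i$, and their \v Cech nerves consist of smooth projective schemes. The map from the totalization to the $r$-th partial totalization is an $r$-approximation, and the latter is a limit over a finite poset. So we may assume that the $\mathfrak X_i=X_i$ are schemes.

Add a disjoint copy of $\Spec\OO_K$ to the diagram, and let $I$ be the enlarged poset. For $J\subset I$, put $X_J=X_{\min J}$ if $J$ is a nonempty chain, $X_\emptyset=\Spec\OO_K$, and $X_J=\emptyset$ otherwise. The total fibre of the cube $J\mapsto H(X_J)$ is the original limit, shifted by $[-1]$.

By descending induction on $|J|$ we construct a cube of closed immersions between schemes $Y_J=X_J\times\mathbb P^{m_J}$. It lies over the cube $(X_J)$, and carries a compatible ample line bundle $\mathcal L$ whose degree on each factor $\mathbb P^{m_J}$ is prime to $p$. Given the $Y_{J'}$ for $J'\supsetneq J$, glue them along the closed immersions to a projective scheme $\partial Y_J$. It maps to $X_J$, and $\mathcal L$ is ample on it. Let $\mathcal A$ be ample on $X_J$. For large $N$ prime to $p$, the bundle $\mathcal L^N\otimes\mathcal A^{-1}$ embeds $\partial Y_J$ into $Y_J=X_J\times\mathbb P^{m_J}$, where $m_J$ is as large as we like. Use the same $N$ for all $J$ of a given size. Replace $\mathcal L$ by $\mathcal L^N$ on the earlier terms, and put $\mathcal L=\mathcal A\boxtimes\OO(1)$ on $Y_J$.

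We claim that locally there are disjoint sets of coordinates, one for each subset $J'$, such that $Y_J$ has as coordinates those with $J'\supset J$. Indeed, by induction $\partial Y_J$ is locally a union of coordinate subspaces, whose coordinates form a basis of its cotangent space. Lift them to $Y_J$, and complete them to a coordinate system by functions vanishing on $\partial Y_J$. It follows that the $Y_{\{i\}}$ form an arrangement in the projective space $Y_\emptyset$, with intersections $Y_J$.

By Lemma \ref{arr}, the total fibre of $J\mapsto H(Y_J)$ is approximable. The bundle $\mathcal L$ gives a map of cubes $Y_J\to X_J\times B\Gm$. If all $m_J$ are large, it induces $r$-approximations on $H$, by the projective bundle formula. By Lemma \ref{closure}, $(\lim_iH(X_i))\otimes H(B\Gm)$ is approximable, and so is its retract $\lim_iH(X_i)$.
\end{proof}

\begin{remark}\label{limit}
The finiteness hypothesis in Theorem \ref{main} cannot be removed by the same diagrams. The Galois action on the \'etale realization of $\lim_i\E(U_i)$ factors through the metabelian extension of $L$ that splits $T$ and $S$. To realize all torsion $F$-gauges one would need a further source of schemes.
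\end{remark}

\end{document}
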